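\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title{On the gradient flow and the \L ojasiewicz exponent\\ of hyperk\"ahler moment maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a compact Lie group act linearly on a quaternionic vector space with hyperk\"ahler moment map $\mu$, and let $\zeta$ be central. For a torus, the function $f=\|\mu-\zeta\|^2$ is known to satisfy a global \L ojasiewicz inequality, its gradient trajectories are bounded, and the Kirwan map is surjective. We decide whether these three properties extend to nonabelian groups. For every group, the inequality holds with the optimal Kurdyka--\L ojasiewicz exponent $1/4$ on a whole sublevel set of $f$, and on the whole space if $\zeta=0$. The same exponent is valid at every zero of a moment map on an arbitrary hyperk\"ahler manifold. At positive levels the inequality can fail: for $SU(2)^2\times U(1)^2$ and an open set of regular real parameters, some gradient trajectories escape to infinity. It also fails for the complex moment map. Finally, a linear action of $SU(2)\times U(1)^2$ on $\mathbb H^6$ has a smooth quotient whose Kirwan map is not surjective.
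\end{abstract}

\section{Introduction}

Let $V$ be a Euclidean space with orthogonal complex structures $I_1,I_2,I_3=I_1I_2$, and let a compact Lie group $G$ act on $V$ by orthogonal maps that commute with them. Fix an invariant inner product on the Lie algebra $\g$. We study the nonconvex problem
\begin{equation}\label{eq:obj}
\min_{x\in V}\ f(x)=\|\mu(x)-\zeta\|^2,\qquad
\ip{\mu_a(x)}{\theta}=\tfrac12\ip{I_a\theta x}{x}\quad(\theta\in\g,\ a=1,2,3).
\end{equation}
Here $\mu=(\mu_1,\mu_2,\mu_3)\colon V\to\g^3$ is the hyperk\"ahler moment map, and the parameter $\zeta\in\g^3$ is central, that is, fixed by $G$. Up to a constant, $f$ is the sum of a quartic and a quadratic form. Its zeros modulo $G$ form the hyperk\"ahler quotient $\mu^{-1}(\zeta)/G$ of \cite{HKLR}. Examples include instanton moduli spaces, toric hyperk\"ahler varieties and Nakajima's quiver varieties \cite{Nak}.

For a proper symplectic moment map, Kirwan \cite{Kir} computed the cohomology of the quotient from the gradient flow of the norm-square. One would like to do the same with \eqref{eq:obj}. The first obstacle is that $f$ is usually not proper, so it is unclear whether the flow converges at all.

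\subsection{Related Work and Geometric Concepts}

The Morse theory of $f$ involves the following properties.
\begin{itemize}
\item[$(\mathcal P_1)$] \emph{Global \L ojasiewicz inequality.} For every level $\ell\ge0$ there are $c,\varepsilon>0$ and $\vartheta\in(0,1)$ such that $\|\nabla f(x)\|\ge c|f(x)-\ell|^{1-\vartheta}$ for all $x\in V$ with $|f(x)-\ell|<\varepsilon$.
\item[$(\mathcal P_2)$] \emph{Flow-closedness.} Every forward trajectory of $\dot x=-\nabla f(x)$ is bounded.
\item[$(\mathcal P_3)$] \emph{Kirwan surjectivity.} If $\zeta$ is a regular value of $\mu$, the Kirwan map $H^*_G(V;\Q)\to H^*_G(\mu^{-1}(\zeta);\Q)$ is onto.
\end{itemize}
We call $\vartheta$ the Kurdyka--\L ojasiewicz (KL) exponent. The classical \L ojasiewicz inequality holds near each point, whereas $(\mathcal P_1)$ is uniform on a noncompact set. It forces every trajectory to have finite length and hence implies $(\mathcal P_2)$.

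Neeman \cite{Nee} proved the inequality with $\vartheta=1/4$ for the homogeneous K\"ahler moment map of a torus. Fisher \cite{Fis} established $(\mathcal P_1)$ for K\"ahler moment maps of all compact groups. For tori he deduced it also for $f$ and for the norm-square of the complex moment map $\mu_2+i\mu_3$. He left the nonabelian hyperk\"ahler case open. The difficulty is that the gradients of the three summands of $f$ are no longer orthogonal and may cancel. Local models of singular hyperk\"ahler quotients \cite{May} describe a complex symplectic structure and do not control $\nabla f$. A lower bound on $\nabla f$, with a stronger exponent and for particular representations, enters the compactness theorem of Walpuski and Zhang \cite{WZ}.

Property $(\mathcal P_3)$ has been conjectured for linear actions on cotangent spaces, see \cite{Pro,HP}. It holds for tori \cite{Kon} and for quiver varieties \cite{MN1}, and a sufficient criterion is given in \cite{JKK}. McGerty and Nevins \cite{MN2} showed that surjectivity fails for an action on $T^*(SL_n\times\C^n)$, which is not a vector space. We are not aware of an earlier linear counterexample.

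Our method starts from the work of Zhang, Milzarek, Wen and Yin \cite{ZMWY} on quartic-quadratic problems on the sphere. Their Lemma~6.1 gives the KL exponent $1/4$ for $\||\mathbf y|^2-|\mathbf z|^2\|^2$, which is the norm-square of a shifted torus moment map. They split the coordinates into the support of $\mathbf z$ and its complement. On the support the gradient controls the residual linearly, and on the complement the residual is a pure quadratic, which produces the exponent. KL exponents of factorization problems with continuous symmetry have recently been computed in \cite{JO,ERA}.

\subsection{Contributions}

We replace the support of a vector by its isotropy algebra. The nonabelian form of the splitting in \cite{ZMWY} is Lemma~\ref{lem:split}, whose proof is an induction of the kind familiar from the slice theorem. It separates $\g$ into directions that move a point very fast and a subalgebra that fixes a nearby point. On the first part the cancellation in $\nabla f$ is of lower order. On the second part Euler's identity rules it out.

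This proves $(\mathcal P_1)$ at the level $\ell=0$ for every $G$ and $\zeta$, with $\vartheta=1/4$ and a constant independent of $\zeta$ (Theorem~\ref{thm:kl}). For $\zeta=0$ it proves $(\mathcal P_1)$ at all levels. We obtain a uniform convergence rate, a square-root error bound and a deformation retraction onto $\mu^{-1}(\zeta)$. The local statement extends to all hyperk\"ahler manifolds (Theorem~\ref{thm:local}).

We then show that the restriction to $\ell=0$ is necessary. Properties $(\mathcal P_1)$ and $(\mathcal P_2)$ fail for a nonempty quotient with a regular parameter of the form $\zeta=(\zeta_1,0,0)$ (Theorem~\ref{thm:escape}). In the same representation, the norm-square of the complex moment map violates $(\mathcal P_1)$ already at the level zero (Theorem~\ref{thm:complex}). Lastly, $(\mathcal P_3)$ is false for linear actions (Theorem~\ref{thm:kirwan}). This last argument is elementary and does not use the splitting.

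\subsection{Organization and Notations}

Section~\ref{sec:calc} contains the gradient formulas and the splitting lemma, and Section~\ref{sec:kl} estimates the KL exponent. Section~\ref{sec:levels} treats the positive levels and the complex moment map. Section~\ref{sec:min} concerns the topology of the set of global minimizers.

We write $\xi=\mu(x)-\zeta$ for the residual. The isotropy algebra of $x$ is $\{\theta\in\g:\theta x=0\}$. For a subalgebra $\h$, we set $V^\h=\{x:\h x=0\}$ and denote the orthogonal projection $\g^3\to\h^3$ by $\pi_\h$. The traceless part of a matrix $M$ is $M_0$, the matrix units are $E_{jk}$, and matrix norms are Frobenius norms. Constants $C$ may change from line to line and do not depend on the index of a sequence.

\section{Quaternionic Calculus and Isotropy Splitting}\label{sec:calc}

For $\theta=(\theta_1,\theta_2,\theta_3)\in\g^3$, the operator $D_\theta=\sum_aI_a\theta_a$ on $V$ is symmetric, and
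\begin{equation}\label{eq:grad}
\ip{\mu(x)}{\theta}=\tfrac12\ip{D_\theta x}{x},\qquad
d\mu(x)^*\theta=D_\theta x,\qquad \nabla f(x)=2D_\xi x .
\end{equation}
The following standard identity measures the possible cancellation.

\begin{lemma}\label{lem:cross}
For all $x\in V$ and $\theta\in\g^3$,
\[
\|D_\theta x\|^2=\sum_a\|\theta_ax\|^2+2\sum_{(a,b,c)\ \mathrm{cyclic}}\ip{\xi_c}{[\theta_a,\theta_b]}.
\]
In particular, $\sum_a\|\theta_ax\|^2\le\|D_\theta x\|^2+C\|\xi\|\|\theta\|^2$ with $C$ depending only on $\g$.
\end{lemma}

\begin{proof}
For cyclic $(a,b,c)$, the number $\ip{I_a\theta_ax}{I_b\theta_bx}$ equals both $\ip{I_c\theta_a\theta_bx}{x}$ and $-\ip{I_c\theta_b\theta_ax}{x}$. Hence it equals $\ip{\mu_c(x)}{[\theta_a,\theta_b]}$. Since $\zeta_c$ is central, it is orthogonal to all brackets, and $\mu_c(x)$ can be replaced by $\xi_c$.
\end{proof}

The next lemma uses only that the action is orthogonal. For the standard torus action on $\C^d$, it separates the coordinates that diverge from those that stay bounded.

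\begin{lemma}[Isotropy Splitting]\label{lem:split}
Let a compact Lie group $G$ act orthogonally on $V$, and let $(x_n)$ be a sequence in $V$. After passing to a subsequence and replacing each $x_n$ by a point of its orbit, there is a subalgebra $\h\subset\g$ with the following properties. Write $x_n=p_n+y_n$ with $p_n\in V^\h$ and $y_n\perp V^\h$. Then
\begin{itemize}
\item[(a)] the sequence $(y_n)$ is bounded;
\item[(b)] $\|\theta x_n\|\ge R_n\|\theta\|$ for all $\theta\in\h^\perp$, where $R_n\to\infty$.
\end{itemize}
Moreover, $\h$ is the isotropy algebra of $p_n$ for all large $n$.
\end{lemma}

\begin{proof}
The last claim follows from (a) and (b), because $\|\theta p_n\|\ge(R_n-C)\|\theta\|$ on $\h^\perp$. We prove (a) and (b) by induction on $\dim G$. Let $x_n'$ be the component of $x_n$ orthogonal to $V^\g$, and put $r_n=\|x_n'\|$.

\emph{Case 1. A subsequence of $(r_n)$ is bounded.} Take $\h=\g$. This covers $\dim G=0$.

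\emph{Case 2. $r_n\to\infty$.} We may assume $x_n'/r_n\to e$. The unit vector $e$ is orthogonal to $V^\g$, so its stabilizer $K$ has smaller dimension than $G$. Replace $x_n$ by a point of its orbit that maximizes the inner product with $e$. We still have $x_n'/r_n\to e$, and maximality gives $x_n\in N:=(\g e)^\perp$. Both facts are preserved by the action of $K$. The induction hypothesis for $K$ provides $\h\subset\kk$ such that (a) holds and $\|\theta x_n\|\ge R_n'\|\theta\|$ on $\kk\cap\h^\perp$, with $R_n'\to\infty$.

Now let $\theta=\theta'+\theta''$ with $\theta'\in\kk^\perp$ and $\theta''\in\kk\cap\h^\perp$, and let $\Pi$ be the orthogonal projection onto $\g e$. As $N$ is $K$-invariant, $\Pi\theta''x_n=0$. Therefore
\[
\Pi\theta x_n=r_n\bigl(\theta'e+o(\|\theta'\|)\bigr).
\]
The map $\theta'\mapsto\theta'e$ is injective on $\kk^\perp$, so $r_n\|\theta'\|\le C\|\theta x_n\|$ for large $n$. It follows that
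\[
R_n'\|\theta''\|\le\|\theta''x_n\|\le\|\theta x_n\|+Cr_n\|\theta'\|\le C\|\theta x_n\|.
\]
Thus $\|\theta\|\le C(1/r_n+1/R_n')\|\theta x_n\|$, which is (b).
\end{proof}

Our examples are cotangent spaces $V=W\oplus W^*$ of unitary representations $W$. We write points as pairs $(p,q)$ of a column and a row, with $I_1=i$ and $I_2(p,q)=(-q^*,p^*)$. Then
\[
2\ip{\mu_1}{\theta}=p^*i\theta p-q\,i\theta q^*,\qquad
\ip{\mu_2}{\theta}+i\ip{\mu_3}{\theta}=q\theta p .
\]
For products of unitary and special unitary groups with their trace forms, we identify $2\mu_1$ with a tuple $\mu_\R$ of Hermitian matrices and $\mu_2+i\mu_3$ with a tuple $\mu_\C$ of complex matrices. If $\zeta=(\zeta_1,0,0)$ and $\tau$ corresponds to $2\zeta_1$, then
\begin{equation}\label{eq:RC}
4f=\|\mu_\R-\tau\|^2+4\|\mu_\C\|^2 .
\end{equation}

\section{Estimation of the Kurdyka--\L ojasiewicz Exponent}\label{sec:kl}

For central $\zeta$, define
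\[
\gamma(\zeta)=\min\{\|\pi_\h\zeta\|:\ \h\text{ is an isotropy algebra and }\pi_\h\zeta\ne0\},\qquad\gamma(0)=\infty .
\]
A representation of a compact Lie group has finitely many orbit types \cite{Bre}, and $\|\pi_\h\zeta\|$ depends only on the conjugacy class of $\h$. Hence $\gamma(\zeta)>0$.

\begin{theorem}[Global Inequality at the Level Zero]\label{thm:kl}
There is a constant $c>0$, depending only on the representation and the inner products, such that for every central $\zeta$,
\begin{equation}\label{eq:kl}
\|\nabla f(x)\|\ge c\,f(x)^{3/4}\qquad\text{for all }x\in\mathcal S:=\{x\in V:\|\mu(x)-\zeta\|\le c\,\gamma(\zeta)\}.
\end{equation}
For $\zeta=0$ the inequality holds on all of $V$, and $f$ has property $(\mathcal P_1)$.
\end{theorem}

\begin{proof}
Suppose that \eqref{eq:kl} fails with $c=1/n$ at $(x_n,\zeta_n)$, for each $n$. Then $\xi_n=\mu(x_n)-\zeta_n$ is nonzero. The statement is invariant under $(x,\zeta)\mapsto(\lambda x,\lambda^2\zeta)$ for $\lambda>0$, so we may assume
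\[
\|\xi_n\|=1,\qquad\gamma(\zeta_n)\ge n,\qquad D_{\xi_n}x_n\to0 .
\]
These conditions are $G$-invariant. Apply Lemma~\ref{lem:split} and drop the index $n$. Write $\xi=\xi'+\xi''$ with $\xi''=\pi_\h\xi$.

\emph{Step 1. The residual along $\h$ is a pure quadratic.} For $\theta\in\h^3$ we have $D_\theta p=0$, so $\pi_\h\mu(x)=\pi_\h\mu(y)$. Consequently $\pi_\h\zeta=\pi_\h\mu(y)-\xi''$ is bounded. Since $\h$ is an isotropy algebra and $\gamma(\zeta)\to\infty$, we get $\pi_\h\zeta=0$ for large $n$. Thus $\xi''=\pi_\h\mu(y)$.

\emph{Step 2. The residual along $\h^\perp$ vanishes in the limit.} The vector $D_{\xi'}x=D_\xi x-D_{\xi''}y$ is bounded. By Lemmas~\ref{lem:cross} and~\ref{lem:split}(b),
\[
R_n^2\|\xi'\|^2\le\sum_a\|\xi_a'x\|^2\le C .
\]
Hence $\xi'\to0$ and $\|\xi''\|\to1$.

\emph{Step 3. The mixed term is bounded.} Put $B=d\mu(p)y$, so that
\[
(\mu(p)-\zeta)+B=\xi-\mu(y).
\]
The right-hand side is bounded. Let $H$ be the identity component of the stabilizer of $p$. The vector $\mu(p)-\zeta$ is $H$-invariant. The linear map $d\mu(p)$ is $H$-equivariant, and $y$ has $H$-average zero because $y\perp V^\h$. So $B$ has $H$-average zero and is orthogonal to $\mu(p)-\zeta$. Therefore $B$ is bounded.

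We now test the gradient against $y$. By \eqref{eq:grad} and the three steps,
\[
\ip{D_\xi x}{y}=\ip{D_{\xi''}y}{y}+\ip{D_{\xi'}x}{y}
=2\|\xi''\|^2+\ip{\xi'}{B+2\mu(y)}\longrightarrow2 .
\]
The left-hand side tends to zero, since $D_\xi x\to0$ and $y$ is bounded. This contradiction proves \eqref{eq:kl}.

If $\zeta=0$, then $\mathcal S=V$. In that case \eqref{eq:kl} also bounds $\|\nabla f\|$ away from zero near each positive level, which gives $(\mathcal P_1)$.
\end{proof}

\begin{remark}
The exponent is optimal. If $\zeta=0$ and $\mu(x)\neq0$, then $f(\lambda x)$ and $\|\nabla f(\lambda x)\|$ have exact orders $\lambda^4$ and $\lambda^3$ as $\lambda\to0$.
\end{remark}

The consequences for the flow follow by \L ojasiewicz's length estimate, as in \cite{Ler} for proper symplectic moment maps. Trajectories exist for all $t\ge0$, because $\|x(t)-x(0)\|^2\le t f(x(0))$.

\begin{corollary}\label{cor:flow}
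Every trajectory that starts in $\mathcal S$ converges to a point $x_\infty\in\mu^{-1}(\zeta)$, and
\[
f(x(t))\le\frac{4}{c^4t^2},\qquad\|x(t)-x_\infty\|\le\frac4c f(x(t))^{1/4}\le\frac{4\sqrt2}{c^2\sqrt t}.
\]
In particular, $\operatorname{dist}(x,\mu^{-1}(\zeta))\le4c^{-1}\|\mu(x)-\zeta\|^{1/2}$ on $\mathcal S$, and $\mu^{-1}(\zeta)$ is an equivariant strong deformation retract of $\mathcal S$.
\end{corollary}

\begin{proof}
The set $\mathcal S$ is forward invariant. While $f>0$, inequality \eqref{eq:kl} yields $\frac{d}{dt}f^{-1/2}\ge c^2/2$ and $\frac{d}{dt}f^{1/4}\le-\frac c4\|\dot x\|$. Integration gives the two estimates. They are uniform on $\mathcal S$, so the flow extends continuously to $t=\infty$.
\end{proof}

Flatness of $V$ is needed only for the uniformity at infinity.

\begin{theorem}[Local Inequality on Manifolds]\label{thm:local}
Let a compact Lie group $G$ act on a hyperk\"ahler manifold with equivariant moment map $\mu$, and let $\zeta=\mu(x_0)$ be central. Then $f=\|\mu-\zeta\|^2$ satisfies $\|\nabla f\|\ge cf^{3/4}$ near $x_0$ for some $c>0$.
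\end{theorem}

\begin{proof}
Let $\theta x$ denote the generating vector field of $\theta$ at $x$. The gradient formula in \eqref{eq:grad} remains valid. So does the inequality of Lemma~\ref{lem:cross}, because equivariance gives $\ip{I_c\theta_ax}{\theta_bx}=\pm\ip{\mu_c(x)}{[\theta_a,\theta_b]}$.

Suppose that $x_n\to x_0$ and $\|\nabla f(x_n)\|=o(s_n^3)$, where $s_n^2=\|\xi(x_n)\|>0$. In normal coordinates on the tangent space $T$ at $x_0$, the stabilizer $K$ of $x_0$ acts linearly. After moving $x_n$ to a point of its orbit nearest to $x_0$, we have $x_n\in(\g x_0)^\perp$. Apply Lemma~\ref{lem:split} to $K$ and the sequence $x_n/s_n$. This gives $\h\subset\kk$ and $x_n=p_n+y_n$ with $p_n\in T^\h$, $y_n\perp T^\h$ and $y_n=O(s_n)$.

For $\theta'\in\kk^\perp$ we have $\theta'x_n=\theta'x_0+o(\|\theta'\|)$. The last paragraph of the proof of that lemma therefore applies with $r_n=1$. Since $s_n\to0$, it gives $\|\theta x_n\|\ge R_ns_n\|\theta\|$ on the whole orthogonal complement of $\h$ in $\g$, with $R_n\to\infty$.

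Drop the index and write $\xi=\xi'+\xi''$ as before. The differential of $\xi''$ vanishes at every point of $T^\h$, and $\xi''(x_0)=0$. So $\xi''$ vanishes to second order along $T^\h$, and Taylor's formula gives
\[
d\xi''(x)y=2\xi''(x)+O(s^3).
\]
As in Step~2, $D_{\xi'}x=O(s^3)$ and hence $\xi'(x)=o(s^2)$. As in Step~3, the two terms of $\xi(p)+d\xi(p)y=O(s^2)$ are orthogonal, and hence $d\xi(x)y=O(s^2)$. Altogether,
\[
df(x)y=2\ip{\xi(x)}{d\xi(x)y}=4s^4+o(s^4).
\]
This contradicts $\|\nabla f(x)\|=o(s^3)$ and $y=O(s)$.
\end{proof}

\section{Geometric Analysis of the Positive Levels}\label{sec:levels}

In this section $G=SU(2)\times SU(2)\times U(1)\times U(1)$ acts on triples of complex $2\times2$ matrices by
\[
(g_1,g_2,t_1,t_2)\cdot(X,P_1,P_2)=(g_1Xg_2^{-1},\ t_1g_1P_1,\ t_2g_2P_2).
\]
We denote the dual variables by $(Y,Q_1,Q_2)$, so that $V\cong\mathbb H^{12}$. The moment maps are
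\begin{align*}
\mu_\R=\bigl(&(XX^*-Y^*Y+P_1P_1^*-Q_1^*Q_1)_0,\ (YY^*-X^*X+P_2P_2^*-Q_2^*Q_2)_0,\\
&\|P_1\|^2-\|Q_1\|^2,\ \|P_2\|^2-\|Q_2\|^2\bigr),\\
\mu_\C=\bigl(&(XY+P_1Q_1)_0,\ (-YX+P_2Q_2)_0,\ \tr P_1Q_1,\ \tr P_2Q_2\bigr).
\end{align*}
We take $\tau=(0,0,\tau_1,\tau_2)$ in \eqref{eq:RC}, with
\begin{equation}\label{eq:tau}
0<7\tau_1<\tau_2 .
\end{equation}

\begin{lemma}\label{lem:regular}
The set $\mu^{-1}(\zeta)$ is nonempty, and $\zeta$ is a regular value of $\mu$.
\end{lemma}

\begin{proof}
A solution is given by $P_l=\sqrt{\tau_l/2}\,\mathrm{Id}$ for $l=1,2$, with all other matrices zero.

Let $\theta=(A_1,A_2,it_1,it_2)\in\g$ annihilate $x\in\mu^{-1}(\zeta)$. Then $\ip{\mu_1(x)}{\theta}=0$, that is, $\tau_1t_1+\tau_2t_2=0$. Since $P_l\ne0$, the eigenvalues of $A_l$ are $\pm it_l$. If $(X,Y)\ne0$, then $A_1$ and $A_2$ share an eigenvalue, so $|t_1|=|t_2|$ and hence $t_1=t_2=0$. If $X=Y=0$, then $(A_1,0,it_1,0)$ annihilates $x$ as well, and again $t_1=t_2=0$. Thus $\theta=0$. By Lemma~\ref{lem:cross} with $\xi=0$, the map $d\mu(x)^*$ is injective.
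\end{proof}

\subsection{A six-dimensional reduction}

Let $L\subset V$ be the real subspace with orthonormal coordinates $(r_1,r_2,s,u,v,w)$ given by
\[
X=\diag(r_1,r_2),\quad Y=sE_{21},\quad P_1=vE_{21},\quad Q_1=uE_{11},\quad P_2=wE_{11},\quad Q_2=0 .
\]

\begin{lemma}\label{lem:L}
The gradients of $f$ and of $\|\mu_\C\|^2$ are tangent to $L$. On $L$ we have $\|\mu_\C\|^2=m^2+r_1^2s^2$ and
\begin{equation}\label{eq:F}
F:=8f=\alpha^2+\beta^2+8m^2+8r_1^2s^2+2(v^2-u^2-\tau_1)^2+2(w^2-\tau_2)^2,
\end{equation}
where
\[
\alpha=r_2^2-r_1^2+s^2+u^2+v^2,\qquad\beta=r_1^2-r_2^2+s^2-w^2,\qquad m=r_2s+uv .
\]
\end{lemma}

\begin{proof}
The following linear isometries preserve both $\|\mu_\R-\tau\|$ and $\|\mu_\C\|$:
\begin{itemize}
\item complex conjugation of all entries;
\item the map $(P_l,Q_l)\mapsto(P_lJ,JQ_l)$ for $l=1,2$, where $J=\diag(1,-1)$;
\item for $|z|=1$, multiplication of $(Y,Q_1,Q_2)$ by $z^2$, followed by the action of $(g,g,z,z^{-1})\in G$ with $g=\diag(z,z^{-1})$.
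\end{itemize}
The entries fixed by the third family are the diagonal of $X$, the entry $Y_{21}$, the second row of $P_1$, the first column of $Q_1$ and the first row of $P_2$. So the common fixed space of all these isometries is $L$. The gradient of an invariant function at a fixed point is itself fixed, which proves the first claim.

On $L$, the first two components of $\mu_\R$ are $\frac\alpha2\diag(-1,1)$ and $\frac\beta2\diag(-1,1)$, and the last two are $v^2-u^2$ and $w^2$. Also $\mu_\C=(mE_{21},-r_1sE_{21},0,0)$. Now use \eqref{eq:RC}.
\end{proof}

\begin{lemma}\label{lem:crit}
Every critical point of $F$ on $L$ satisfies $F\ge\frac13(\tau_2-\tau_1)^2$.
\end{lemma}

\begin{proof}
We use the elementary bound $\lambda w^4+2(w^2-\tau_2)^2\ge\frac{2\lambda}{\lambda+2}\tau_2^2$ for $\lambda>0$.

\emph{Case 1. $r_1=0$.} Then $\alpha-\beta\ge w^2$, so $\alpha^2+\beta^2\ge\frac12w^4$ and $F\ge\frac25\tau_2^2$.

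\emph{Case 2. $r_1s\ne0$.} We have
\begin{align*}
\partial_{r_1}F&=4r_1(\beta-\alpha+4s^2),\\
\partial_{r_2}F&=4r_2(\alpha-\beta)+16ms,\\
\partial_sF&=4s(\alpha+\beta)+16mr_2+16r_1^2s .
\end{align*}
Setting these to zero gives, in turn, $\alpha-\beta=4s^2$, $m=-r_2s$ and $\alpha+\beta=4(r_2^2-r_1^2)$. Hence
\[
\beta=2(r_2^2-r_1^2-s^2)=-2(\beta+w^2),
\]
so $\beta=-\frac23w^2$. It follows that $F\ge\frac49w^4+2(w^2-\tau_2)^2\ge\frac4{11}\tau_2^2$.

\emph{Case 3. $s=0$.} Put $h=u^2+v^2$. Then $\alpha+\beta=h-w^2$, and
\[
8u^2v^2+2(v^2-u^2-\tau_1)^2=2h^2-4\tau_1(v^2-u^2)+2\tau_1^2\ge2(h-\tau_1)^2 .
\]
By the Cauchy--Schwarz inequality,
\[
F\ge2(h-\tau_1)^2+\tfrac12(w^2-h)^2+2(\tau_2-w^2)^2\ge\tfrac13(\tau_2-\tau_1)^2 .
\]
The bounds in Cases 1 and 2 are larger than this one, which completes the proof.
\end{proof}

\subsection{Unbounded trajectories}

As $X$ tends to infinity along the identity matrix, the two copies of $SU(2)$ are broken to their diagonal. The function that remains of $F$ is a convex quadratic in $(u^2,v^2,w^2)$, as in the diagonal case of \cite{ZMWY}. Its minimizer dictates the curve used in the next proof.

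\begin{theorem}[Failure of Flow-Closedness]\label{thm:escape}
Under \eqref{eq:tau}, the set $\mathcal U=\{x\in L:F(x)<\frac13(\tau_2-\tau_1)^2\}$ is nonempty, and every trajectory of $-\nabla f$ that starts in $\mathcal U$ satisfies $\|x(t)\|\to\infty$. Hence $f$ has neither property $(\mathcal P_1)$ nor property $(\mathcal P_2)$.
\end{theorem}

\begin{proof}
Let $h=\frac27\tau_2$, so that $h>2\tau_1$. For $r>0$ choose the point of $L$ with
\[
u^2=\tfrac h2-\tau_1,\quad v^2=\tfrac h2+\tau_1,\quad w^2=3h,\quad r_1^2=r^2+2h,\quad r_2=r,\quad s=-\frac{uv}{2r}.
\]
As $r\to\infty$, both $\alpha$ and $\beta$ tend to $-h$, and $8m^2+8r_1^2s^2$ tends to $4u^2v^2=h^2-4\tau_1^2$. The last two terms of \eqref{eq:F} equal $2\tau_1^2$ and $h^2/2$. Therefore
\[
F\longrightarrow\tfrac27\tau_2^2-2\tau_1^2=\tfrac13(\tau_2-\tau_1)^2-\tfrac1{21}(\tau_2-7\tau_1)^2,
\]
and the point lies in $\mathcal U$ for large $r$.

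A trajectory that starts in $\mathcal U$ stays in $L$ by Lemma~\ref{lem:L}, and $F$ decreases along it. Any accumulation point would be a critical point in $\mathcal U$, which Lemma~\ref{lem:crit} excludes. Hence $\|x(t)\|\to\infty$. An inequality as in $(\mathcal P_1)$ at the level $\ell=\lim f(x(t))$ would give the trajectory finite length, so it cannot hold.
\end{proof}

\subsection{The complex moment map}

One may try to run the Morse theory with $f_\C=\|\mu_\C\|^2$ in place of $f$. Its trajectories are bounded because it is homogeneous. However, the analogue of Theorem~\ref{thm:kl} is false.

\begin{theorem}\label{thm:complex}
For the representation of this section and every $\ell>0$, we have $\inf\{\|\nabla f_\C(x)\|:f_\C(x)=\ell\}=0$. Hence $f_\C$ violates $(\mathcal P_1)$ at the level zero for every exponent.
\end{theorem}

\begin{proof}
On $L$, take $r_2=1$, $r_1=u=v=\delta$, $w=0$ and $s=-\delta^2/(1+\delta^2)$. Then $m=\delta^4/(1+\delta^2)$ and $f_\C=\delta^6/(1+\delta^2)$. The derivative $\partial_sf_\C=2mr_2+2r_1^2s$ vanishes. The other partial derivatives are $2r_1s^2$, $2ms$, $2mv$, $2mu$ and $0$, all of which are $O(\delta^5)$. By Lemma~\ref{lem:L},
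\[
\|\nabla f_\C\|\,f_\C^{-3/4}=O(\delta^{1/2})\qquad(\delta\to0).
\]
This ratio is invariant under scaling, so we may rescale the points to any level $\ell>0$.
\end{proof}

\section{Geometric Analysis of the Set of Global Minimizers}\label{sec:min}

Theorem~\ref{thm:escape} obstructs one way of proving $(\mathcal P_3)$. We now show that the property itself fails. Let $G=SU(2)\times U(1)\times U(1)$ act on $W=\C^2\oplus\C^2\oplus\C^2$ by
\[
(g,t_1,t_2)\cdot(p_0,p_1,p_2)=(gp_0,\ t_1gp_1,\ t_2gp_2),
\]
and denote the dual rows by $q_0,q_1,q_2$. For $0<\tau_1<\tau_2$, let $Z=\mu^{-1}(\zeta)\subset\mathbb H^6$ be defined by
\begin{equation}\label{eq:Z}
\sum_{l=0}^2(p_lp_l^*-q_l^*q_l)_0=0,\quad\sum_{l=0}^2(p_lq_l)_0=0,\quad
\|p_l\|^2-\|q_l\|^2=\tau_l,\quad q_lp_l=0\quad(l=1,2).
\end{equation}

\begin{lemma}\label{lem:free}
On $Z$ we have $(p_0,q_0)\ne0$, and $G$ acts freely.
\end{lemma}

\begin{proof}
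Suppose that $p_0=q_0=0$. For $l=1,2$ the vectors $p_l$ and $q_l^*$ are orthogonal. So $p_lq_l$ is traceless, and $(p_lp_l^*-q_l^*q_l)_0$ has the eigenvalues $\pm\frac12(\|p_l\|^2+\|q_l\|^2)$. By the first two equations in \eqref{eq:Z}, neither $\|p_l\|^2+\|q_l\|^2$ nor $\|p_l\|\|q_l\|$ depends on $l$. This gives $\tau_1^2=\tau_2^2$, a contradiction.

An element $(g,t_1,t_2)$ that fixes a point of $Z$ thus has $g=1$. Then $t_1=t_2=1$, since $p_1,p_2\ne0$.
\end{proof}

By \cite{HKLR}, the quotient $\mathcal M=Z/G$ is a smooth hyperk\"ahler manifold of real dimension $4$. With respect to $I_1$ it is a complex surface with trivial canonical bundle. The image of the Kirwan map in $H^*(\mathcal M;\Q)$ consists of the characteristic classes of the principal bundle $Z\to\mathcal M$.

\begin{lemma}\label{lem:spheres}
There are an automorphism $\sigma$ of $Z$ that commutes with $G$ and a smooth rational curve $S\subset\mathcal M$ such that $S$ and $\sigma(S)$ are disjoint and lie in the same connected component of $\mathcal M$.
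\end{lemma}

\begin{proof}
Let $\epsilon=E_{12}-E_{21}$. Define $\sigma(p_0,q_0)=(\epsilon q_0^T,\,p_0^T\epsilon)$, and let $\sigma$ fix the other variables. It commutes with $G$ because $g\epsilon g^T=\epsilon$ for $g\in SU(2)$. The adjugate of a $2\times2$ matrix satisfies $\adj M=-\epsilon M^T\epsilon$ and $(\adj M)_0=-M_0$. Under $\sigma$,
\[
p_0q_0\mapsto-\adj(p_0q_0),\qquad p_0p_0^*\mapsto\adj(q_0^*q_0),\qquad q_0^*q_0\mapsto\adj(p_0p_0^*).
\]
Hence $\sigma$ preserves \eqref{eq:Z}.

Let $S$ be the image of $Z\cap\{q_0=q_1=q_2=0\}$. It is the K\"ahler quotient of $W$, and so a smooth complex curve in $\mathcal M$. Identify traceless Hermitian matrices with $\R^3$ in such a way that $\|(pp^*)_0\|=\|p\|^2$. Modulo the two circles, $(p_lp_l^*)_0=\tau_ln_l$ with arbitrary unit vectors $n_1,n_2$. There is a unique element of $SU(2)$ that moves $p_0\ne0$ to a positive multiple of the first basis vector $e_1$. Thus $S$ is the set of pairs $(n_1,n_2)$ for which $\tau_1n_1+\tau_2n_2$ lies on a fixed open ray from the origin. Since $\tau_1<\tau_2$, each $n_1$ determines exactly one $n_2$. So $S$ is a two-sphere.

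We have $q_0=0$ on $S$ and $p_0=0$ on $\sigma(S)$. The two curves are therefore disjoint by Lemma~\ref{lem:free}. To join them, let $\phi\in[0,\pi/2]$ and set
\[
p_0=\rho\cos\phi\;e_2,\quad q_0=-\rho\sin\phi\;e_1^T,\quad p_1=ve_2,\quad q_1=ue_1^T,\quad p_2=\sqrt{\tau_2}\,e_1,\quad q_2=0,
\]
with $u\ge0$ and $v,\rho>0$. The equations \eqref{eq:Z} become
\[
v^2-u^2=\tau_1,\qquad2uv=\rho^2\sin2\phi,\qquad\rho^2+u^2+v^2=\tau_2 .
\]
The first two determine $u$ and $v$ from $\rho$. The third then reads $\rho^2+(\tau_1^2+\rho^4\sin^22\phi)^{1/2}=\tau_2$. It has a unique solution $\rho>0$, which is continuous in $\phi$. The resulting path starts on $S$ and ends on $\sigma(S)$.
\end{proof}

\begin{theorem}[Failure of Kirwan Surjectivity]\label{thm:kirwan}
The Kirwan map $H^2_G(\mathbb H^6;\Q)\to H^2(\mathcal M;\Q)$ is not surjective. It is not surjective even onto $H^2$ of the connected component that contains $S$.
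\end{theorem}

\begin{proof}
The map that $\sigma$ induces on $\mathcal M$ lifts to an automorphism of the bundle $Z\to\mathcal M$, so it fixes every characteristic class. Hence each class in the image of the Kirwan map has the same integral over $S$ and over $\sigma(S)$.

The canonical bundle of $\mathcal M$ is trivial, so the adjunction formula gives $S\cdot S=-2$. The Poincar\'e dual of the compact curve $S$ therefore has integral $-2$ over $S$ and integral $0$ over the disjoint curve $\sigma(S)$. It is not in the image. Both curves lie in one component, which proves the second claim.
\end{proof}

\begin{remark}
The symmetry $\sigma$ exists because the summand containing $p_0$ is of quaternionic type, so that the centralizer of $G$ has a disconnected orthogonal factor. Such a reflection is well known in gauge theory, where it exchanges the two Higgs branches of $SU(2)$ with two flavors \cite{SW}.
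\end{remark}

\section{Conclusions}

For a linear action of any compact group, the norm-square of the hyperk\"ahler moment map has KL exponent $1/4$ uniformly on a sublevel set, and its gradient flow retracts this set onto the global minimizers. The proof extends the support splitting of \cite{ZMWY} from coordinates to isotropy algebras. In their general form, all three properties $(\mathcal P_1)$, $(\mathcal P_2)$ and $(\mathcal P_3)$ fail for nonabelian groups, already for products of $SU(2)$ and circles. Our examples are not quiver representations. We do not know whether $(\mathcal P_2)$ holds for quivers with generic parameters, or whether $(\mathcal P_3)$ holds for connected groups when $W$ has no summand of quaternionic type.

\end{document}
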